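\documentclass{article}
\usepackage{amssymb,amsthm,amsmath}

\renewcommand{\subsection}[1]{\par\medskip\noindent\refstepcounter{subsection}{\bf (\arabic{section}\alph{subsection}) #1.}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\BF}{\mathbf{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Loc}{\mathit{Loc}}
\newcommand{\Hom}{\mathit{Hom}}
\newcommand{\End}{\mathit{End}}
\newcommand{\Ext}{\mathit{Ext}}
\newcommand{\Pic}{\mathit{Pic}}
\newcommand{\HF}{\mathit{HF}}
\newcommand{\Br}{\mathit{Br}}
\newcommand{\msh}{\mu\mathit{sh}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
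\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Exact Lagrangians in $ADE$ Milnor fibres\\ via twisted periodic microsheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every closed connected exact Lagrangian submanifold in the Milnor fibre of a simple singularity, of complex dimension at least three, is a homotopy sphere. It is isomorphic, in the Fukaya category over the integers, to the image of a vanishing cycle under Dehn twists, and so has primitive homology class. Nothing is assumed about its Maslov class, orientability or homology. The proof combines the sheaf quantization theorem of Nadler-Shende with deformed preprojective algebras in characteristic two, and with tilting theory for Dynkin quivers.
\end{abstract}

\section{Introduction}

\subsection{Exact Lagrangians}
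Let $\Delta$ be one of the Dynkin diagrams $A_m$, $D_m$, $E_6$, $E_7$, $E_8$, with $m$ vertices. Its $n$-dimensional Milnor fibre $Q = Q_\Delta^n \subset \C^{n+1}$ is the hypersurface
\begin{equation}\label{eq:milnor}
z_1^2 + \cdots + z_{n-1}^2 + f_\Delta(x,y) = 1,
\end{equation}
where $f_\Delta$ is respectively $x^2+y^{m+1}$, $x^2y+y^{m-1}$, $x^3+y^4$, $x^3+xy^3$, $x^3+y^5$. As a Liouville manifold, $Q$ is the plumbing of $m$ copies of $T^*S^n$ along $\Delta$. The zero-sections $V_1,\dots,V_m$ form a distinguished collection of vanishing cycles, and their classes are a basis of $H_n(Q;\Z)$. By a {\em standard sphere} we mean the image of some $V_i$ under a product of the Dehn twists $\tau_{V_j}^{\pm 1}$. Closed manifolds will always be connected and nonempty.

\begin{theorem}\label{th:main}
Let $L \subset Q_\Delta^n$, $n \geq 3$, be any closed exact Lagrangian submanifold. Then $L$ is a homotopy sphere. With suitable gradings, it is isomorphic to a standard sphere in the Fukaya category with $\Z$-coefficients. Its homology class is that of a standard sphere, and in particular is primitive.
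\end{theorem}

The vanishing of the Maslov class and the existence of a {\em Spin} structure, which make $L$ an object of that category, are part of the conclusion. The method also gives the optimal bound for disjoint collections.

\begin{theorem}\label{th:disjoint}
Let $L_1,\dots,L_r \subset Q_\Delta^n$, $n \geq 3$, be pairwise disjoint closed exact Lagrangian submanifolds. Then $[L_1],\dots,[L_r]$ are part of a basis of $H_n(Q;\Z)$. Moreover, $r$ is at most the largest number of pairwise non-adjacent vertices of $\Delta$, which is
\begin{equation}
\lceil m/2 \rceil \;\; (A_m), \qquad \lfloor m/2 \rfloor + 1 \;\; (D_m), \qquad 3 \;\; (E_6), \qquad 4 \;\; (E_7, E_8).
\end{equation}
\end{theorem}

The bound is attained by a subset of the $V_i$. These theorems extend the following two results, from \cite{seidel12} and \cite{abouzaid-smith}.

\begin{theorem}[Seidel]
In type $A_m$, a Lagrangian rational homology sphere which is {\em Spin} has primitive homology class. Two of them must intersect if their classes agree mod $2$.
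\end{theorem}

\begin{theorem}[Abouzaid-Smith]
In type $A_2$, a closed exact Lagrangian submanifold with vanishing Maslov class is Floer-theoretically equivalent to a standard sphere. It is a homology sphere with primitive homology class.
\end{theorem}

A Lagrangian rational homology sphere is automatically exact, so Theorems \ref{th:main} and \ref{th:disjoint} apply to it. They also subsume the restrictions on representations of $\pi_1(L)$ found in \cite{seidel12}, since that group is now trivial. In type $A_1$, where $Q = T^*S^n$, Theorem \ref{th:main} is due to Abouzaid and Kragh \cite{abouzaid12,kragh}. For all other $\Delta$, the vanishing of the Maslov class appears to be new. It persists under certain subcritical handle attachments to cotangent bundles \cite{husin-kragh}, but can fail after critical ones \cite{husin}.

For $n = 2$, Ritter \cite{ritter} proved that all closed exact Lagrangians in $Q$ are spheres. In the other direction, Keating \cite{keating} constructed an exact Lagrangian $S^1 \times S^{n-1}$ in the Milnor fibre of every singularity of positive modality, for all $n \geq 2$. So the class of singularities in Theorem \ref{th:main} cannot be enlarged, and the three results together give:

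\begin{corollary}
An isolated hypersurface singularity in at least three variables is simple if and only if every closed exact Lagrangian submanifold of its Milnor fibre is a homotopy sphere. \qed
\end{corollary}

\begin{remark}
We do not determine the Hamiltonian isotopy class of $L$, nor its smooth structure in dimensions where exotic spheres may exist. For $\Delta = A_1$, the isotopy question is the nearby Lagrangian conjecture for $S^n$.
\end{remark}

\subsection{Twisted coefficients}
The main difficulty is that $L$ is not known to be gradable. Following Guillermou's treatment of cotangent bundles \cite{guillermou}, we first give up gradings altogether, by using the coefficients
\begin{equation}\label{eq:K}
k = \bar\F_2, \qquad K = k[\tau^{\pm 1}], \quad |\tau| = 1.
\end{equation}
Arguments based on the vanishing of negative degree morphisms are then unavailable. In exchange, $K$ has homotopy in every degree, so the category associated to $Q$ can be twisted by a class $\zeta \in H^n(Q;k)$. Identify $H_n(Q;\Z) = \Z^m$ with the root lattice of $\Delta$, so that the $[V_i]$ become the simple roots $\alpha_i$. Write $\Loc(Y)$ for the category of local systems of dg $K$-modules on $Y$.

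\begin{theorem}\label{th:twist}
Let $n \geq 3$. For each $\zeta \in H^n(Q;k)$ there is a $k$-linear stable $\infty$-category $\cS_\zeta$, with the following properties.

(i) If $L \subset Q$ is a closed exact Lagrangian submanifold and $\zeta|_L = 0$, there is a fully faithful exact $k$-linear functor $\Loc(L) \rightarrow \cS_\zeta$.

(ii) If $\zeta$ vanishes on no root, then $\cS_\zeta = 0$.

(iii) If $\zeta$ vanishes on exactly one pair of roots $\pm\alpha$, then $\cS_\zeta \simeq \Loc(S^n)$.
\end{theorem}

Choosing $\zeta$ generically subject to $\zeta|_L = 0$ therefore makes $Q$ look like $T^*S^n$ from the point of view of $L$. We deduce that $L$ is a simply-connected mod $2$ homology sphere. At that stage $L$ can be graded, and a tilting argument of Hara-Wemyss \cite{hara-wemyss} completes the classification.

Theorem \ref{th:twist} is proved in Section \ref{sec:twisted}. Part (i) is an application of the quantization theorem of Nadler-Shende \cite{nadler-shende}. Parts (ii) and (iii) come from identifying $\cS_\zeta$ with modules over a derived version of the deformed preprojective algebra of Crawley-Boevey-Holland \cite{cbh}. For $n=2$, twisting by a generic class in $H^2(Q)$ is the idea behind \cite{ritter}, and deformed preprojective algebras appear through bulk deformations in \cite{hlt}. The coefficients \eqref{eq:K} make such a twist available in every dimension. For odd $n$ it involves a unit of odd degree, which forces characteristic $2$.

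We assume $n \geq 3$ for the rest of the paper.

\section{Algebraic background}

\subsection{Periodic local systems}
We regard $K$ as a commutative dg algebra with zero differential. It is a graded field. Hence every dg $K$-module $X$ is quasi-isomorphic to $K \otimes_k H^0(X)$, and a map which vanishes on cohomology is nullhomotopic. Powers of $\tau$ will be used without mention to give maps degree $0$.

For a connected manifold $Y$, $\Loc(Y)$ is the stable $\infty$-category of locally constant sheaves of dg $K$-modules, with no finiteness condition. We write $\Hom$ and $\End$ for morphisms in its homotopy category, in which idempotents split. For an object $E$, let $H(E)$ be the degree zero cohomology of a stalk. This is a representation of $\pi_1(Y)$ over $k$, and we call its dimension the {\em rank} of $E$. Every representation occurs in this way, and a morphism is invertible if it is so on $H(\cdot)$. For closed $Y$, filtering by skeleta gives a spectral sequence with finitely many columns,
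\begin{equation}\label{eq:ss}
H^*\big(Y;\Hom_k(H(E),H(E'))\big) \Longrightarrow \Hom(E,E').
\end{equation}

\begin{lemma}\label{th:basic}
Let $Y$ be closed, and $E$ an object of $\Loc(Y)$.

(i) If $E$ has rank $1$, then $\dim_k \End(E) = \dim_k H^*(Y;k)$.

(ii) An endomorphism of $E$ which acts by zero on $H(E)$ is nilpotent.
\end{lemma}

\begin{proof}
In (i), the unit map from the constant sheaf $K_Y$ to the endomorphism sheaf of $E$ is a quasi-isomorphism. In (ii), the endomorphism is nullhomotopic on any open ball. If $f$ vanishes on an open set $U$ and $g$ on $U'$, then $gf$ vanishes on $U \cup U'$, by the product in cohomology with supports. Now cover $Y$ by finitely many balls.
\end{proof}

Call a nonzero object {\em primary} if each of its endomorphisms is either invertible or nilpotent. Primary objects are indecomposable. By Lemma \ref{th:basic}(ii) and Schur's Lemma, $E$ is primary whenever $H(E)$ is an irreducible representation, of any dimension.

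\subsection{Local systems on spheres}
For $d \geq 2$, the algebra of chains on $\Omega S^d$ is quasi-isomorphic to a free associative algebra on one generator. A local system on $S^d$ is therefore the same as a complex with an endomorphism of degree $1-d$, which we call its {\em holonomy}. In particular, $\Loc(S^n)$ is the derived category of dg modules over $K[u]$, and multiplication by $u$ is a natural endomorphism of its identity functor.

Since $k[u]$-modules have free resolutions of length one, each object $E$ is isomorphic to $K \otimes_k N$, where $N$ is the $k[u]$-module $H(E)$. We denote that object by $N$ as well. There are short exact sequences
\begin{equation}\label{eq:uct}
0 \rightarrow \Ext^1_{k[u]}(N,N') \longrightarrow \Hom(N,N') \longrightarrow \Hom_{k[u]}(N,N') \rightarrow 0.
\end{equation}

\begin{lemma}\label{th:primary}
The primary objects of $\Loc(S^n)$ are $k(u)$ and
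\begin{equation}
N_{\lambda,r} = k[u]/(u-\lambda)^r, \qquad \lambda \in k, \;\; r \geq 1.
\end{equation}
The endomorphism space of $k(u)$ is infinite-dimensional, and that of $N_{\lambda,r}$ has dimension $2r$.
\end{lemma}

\begin{proof}
These objects are primary by Lemma \ref{th:basic}(ii), and \eqref{eq:uct} gives the dimensions. Conversely, let $N$ be primary. If some $u - \lambda$ is nilpotent on $N$, then $N$ is a module over some $k[u]/(u-\lambda)^r$, hence a direct sum of cyclic modules. Otherwise all $u-\lambda$ are invertible, and $N$ is a vector space over $k(u)$. In both cases, indecomposability finishes the proof.
\end{proof}

\subsection{Hearts and tilts\label{subsec:tilts}}
We now return to $\Z$-graded categories. Let $\cH$ be the heart of a bounded $t$-structure on a triangulated category. If the cohomology of an object $M$ with respect to $\cH$ lies in degrees $[b,a]$, then truncation gives
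\begin{equation}\label{eq:extreme}
\Hom(H^aM,H^bM) \cong \Hom^{b-a}(M,M).
\end{equation}
Suppose that $\cH$ has finite length. Any $G \in \cH$ then generates a torsion pair, with $\cF = \{F : \Hom(G,F) = 0\}$ and $\cT = {}^\perp\cF$. Note that $G \in \cT$, and that each nonzero object of $\cT$ receives a nonzero map from $G$. The {\em tilt} \cite{hrs} is the bounded $t$-structure whose nonpositive and nonnegative parts are
\begin{equation}\label{eq:tilt}
\{M : H^{>0}M = 0,\; H^0M \in \cT\}, \qquad \{M : H^{<-1}M = 0,\; H^{-1}M \in \cF\}.
\end{equation}
Its heart contains $\cT$ as a torsion-free class, so $\cT$ is closed under subobjects there.

Let $S$ be a simple object with $\Hom^1(S,S) = 0$, in a linear category with finite-dimensional morphism spaces over an algebraically closed field. The forward {\em simple tilt} at $S$ is the tilt in which $\cF$ consists of sums of copies of $S$, and backward simple tilts are the inverse operations. The simple objects of the forward and backward tilts at $S$ are $S[1]$, respectively $S[-1]$, together with
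\begin{equation}\label{eq:simple-tilt}
\begin{aligned}
& \mathit{Cone}\big(S' \rightarrow \Hom^1(S',S)^\vee \otimes S[1]\big)[-1], \quad \text{respectively} \\
& \mathit{Cone}\big(\Hom^1(S,S') \otimes S[-1] \rightarrow S'\big),
\end{aligned}
\end{equation}
where $S'$ runs over the other simple objects of $\cH$ \cite[Section 5]{king-qiu}.

\section{Dynkin quivers and hypersurfaces}

\subsection{Algebraic definition}
Let $\BF$ be an algebraically closed field of any characteristic, and $\vec\Delta$ an orientation of $\Delta$. Let $\cD = \cD_\BF$ be the derived category of dg modules with finite-dimensional total cohomology over the $n$-Calabi-Yau Ginzburg algebra of $\vec\Delta$. It has a standard heart, consisting of the finite-dimensional $\BF\vec\Delta$-modules. The simple modules $S_1,\dots,S_m$ are $n$-spherical objects which generate $\cD$. The Artin group $\Br$ of $\Delta$ acts on $\cD$, with the generator $g_i$ acting by the twist functor $T_{S_i}$ \cite{seidel-thomas}. There is an exact functor $\iota: D^b(\BF\vec\Delta) \rightarrow \cD$ satisfying
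\begin{equation}\label{eq:immersion}
\Hom^j(\iota E,\iota E') \cong \Hom^j(E,E') \oplus \Hom^{n-j}(E',E)^\vee.
\end{equation}
A heart in $\cD$ is {\em reachable} if it is obtained from the standard one by finitely many simple tilts. We will use the following facts.

\begin{theorem}[King-Qiu, Qiu-Woolf]\label{th:hearts}
(i) Reachable hearts have finite length, with $m$ simple objects. The class of reachable hearts is closed under shifts and under tilting at arbitrary torsion pairs.

(ii) Up to the action of $\Br$, the simple objects of any reachable heart are $\iota E_1,\dots,\iota E_m$, where the $E_i$ are the simple objects of a finite length heart in $D^b(\BF\vec\Delta)$.

(iii) An element of $\Br$ which fixes the isomorphism class of each object of $\cD$ is trivial.
\end{theorem}

Formula \eqref{eq:immersion} and part (ii) are from \cite{king-qiu}. Part (i) follows from the finite type property of $\cD$ in \cite[Section 5]{qiu-woolf}, and (iii) from the freeness of the action on stability conditions proved there.

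Call an object of $\cD$ {\em standard} if it lies in the $\Br$-orbit of a shift of some $S_i$. Write $(\cdot,\cdot)$ for the Cartan form on the root lattice. It is even and positive definite, and is the symmetrized Euler form of $D^b(\BF\vec\Delta)$.

\begin{lemma}\label{th:simples}
The simple objects of a reachable heart are standard.
\end{lemma}

\begin{proof}
We first show that distinct simple objects $S,S'$ of such a heart satisfy $\dim \Hom^*(S,S') \leq 1$. By Theorem \ref{th:hearts}(ii) we may take $S = \iota E$ and $S' = \iota E'$. Here $E,E'$ are shifts of indecomposable modules $B,B'$, and morphisms between them have positive degree. The Auslander-Reiten quiver orders the indecomposable modules in such a way that $\Hom(B,B') \neq 0$ implies $B \leq B'$, while $\Ext^1(B,B') \neq 0$ implies $B' < B$. Hence each of $\Hom^*(E,E')$ and $\Hom^*(E',E)$ is concentrated in one degree. If both were nonzero, those degrees would add up to at least $2$. That would make both $\Ext^1(B,B')$ and $\Ext^1(B',B)$ nonzero, which is impossible. By \eqref{eq:immersion}, $\dim \Hom^*(S,S') = |([E],[E'])|$. This is at most $1$, because $[E]$ and $[E']$ are linearly independent roots.

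It follows that each object \eqref{eq:simple-tilt} is either $S'$ or $T_S^{\pm 1}S'$. If $S$ is standard, then $T_S$ acts on objects as a conjugate of some $g_i$. Now use induction on the number of simple tilts.
\end{proof}

\subsection{Symplectic geometry}
Let $\mathit{Fuk}(Q;\BF)$ be the Fukaya category of closed exact graded {\em Spin} Lagrangian submanifolds. The next statement is well-known; see \cite{seidel-book,seidel12} for type $A_m$. We recall why it holds in all characteristics.

\begin{lemma}\label{th:fukaya}
The split-closed derived category of $\mathit{Fuk}(Q;\BF)$ is equivalent to $\cD_\BF$. The equivalence takes $V_i$, suitably graded, to $S_i$, and the action of $\tau_{V_i}$ on objects to that of $T_{S_i}$.
\end{lemma}

\begin{proof}
Dehn twists act on objects by twist functors \cite[Corollary 17.17]{seidel-book}. The polynomial in \eqref{eq:milnor} is weighted homogeneous of degree $1$, with weights adding up to more than $1$. Hence a power of the monodromy, which is a product of the $\tau_{V_i}$, acts on closed graded Lagrangians by a nonzero shift \cite[Section 4c]{seidel00}. By \cite[Corollary 5.8]{seidel-book}, the $V_i$ are split-generators. The category $\cD$ is split-closed, since it has a bounded $t$-structure. So it suffices to compare the endomorphism $A_\infty$-algebras of $\bigoplus V_i$ and $\bigoplus S_i$.

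In both cases, the cohomology has a basis consisting of the identities, a degree $n$ element at each vertex, and a pair of dual elements for each edge. Because $\Delta$ is a tree, we can match the degrees by grading the $V_i$, and the products by rescaling. For the same reason, formal half-integer shifts of the objects give all edge elements degree $n/2$. In a strictly unital minimal model, an operation with $d \geq 3$ non-identity inputs then has output of degree at least $dn/2 + 2 - d > n$, and so vanishes. Both algebras are therefore formal.
\end{proof}

Under this equivalence, standard objects correspond to graded standard spheres. Let $D_1,\dots,D_m \subset Q$ be cotangent fibres, one for each $V_i$. Intersection numbers with the $D_i$ are coordinates on $H_n(Q;\Z)$, and are computed up to a fixed sign by the Euler characteristics of $\HF^*(D_i,\cdot)$. Those Floer groups extend to cohomological functors on $\cD$. We obtain an isomorphism
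\begin{equation}\label{eq:k0}
K_0(\cD) \cong H_n(Q;\Z)
\end{equation}
which takes each object of the Fukaya category to its homology class.

\section{Proofs of the main theorems}

\subsection{Algebraic results}
The first result recovers topological information from the periodic category of local systems.

\begin{proposition}\label{th:recognition}
Let $L$ be a closed $n$-manifold which admits a fully faithful exact $k$-linear functor $\Phi: \Loc(L) \rightarrow \Loc(S^n)$. Then $H^*(L;\F_2) \cong H^*(S^n;\F_2)$, and $L$ is simply-connected.
\end{proposition}

\begin{proof}
{\em Step 1: cohomology.} The constant sheaf $K_L$ is primary, and has finite-dimensional endomorphism space. By Lemma \ref{th:primary}, $\Phi(K_L) \cong N_{\lambda,r}$ for some $\lambda,r$. Let $f \in \End(K_L)$ correspond to $u-\lambda$. It is nilpotent, so it acts by zero on $H(K_L) = k$, and its cone has rank $2$. On the other hand,
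\begin{equation}
\Phi(\mathit{Cone}(f)) \cong \mathit{Cone}(u-\lambda: N_{\lambda,r} \rightarrow N_{\lambda,r}) \cong N_{\lambda,1} \oplus N_{\lambda,1},
\end{equation}
because a complex of $k[u]$-modules is quasi-isomorphic to its cohomology. Since idempotents split, $\mathit{Cone}(f) \cong E \oplus E'$ with $\Phi(E) \cong \Phi(E') \cong N_{\lambda,1}$. Both summands are nonzero, hence of rank $1$. Lemma \ref{th:basic}(i) gives
\begin{equation}
\dim H^*(L;k) = \dim \End(E) = \dim \End(N_{\lambda,1}) = 2.
\end{equation}

{\em Step 2: primary objects.} Let $q: L \rightarrow S^n$ collapse the complement of a ball. By Step 1, it induces an isomorphism on cohomology with coefficients in any $k$-vector space. Comparing the spectral sequences \eqref{eq:ss} shows that $q^*: \Loc(S^n) \rightarrow \Loc(L)$ is fully faithful. Thus $\Psi = \Phi \circ q^*$ is a fully faithful endofunctor of $\Loc(S^n)$. We claim that every primary object lies in its essential image.

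By Lemma \ref{th:primary}, $\Psi(k(u)) \cong k(u)$, and $\Psi(N_{s,r}) \cong N_{\lambda,r}$ for some $\lambda$ depending on $(s,r)$. The free module $k[u]$ has endomorphism ring $k[u]$. So there is a polynomial $P$ such that multiplication by $u$ on $\Psi(k[u])$ equals $\Psi(P(u))$. Let $h: k[u] \rightarrow N_{s,r}$ be the quotient map. By naturality of $u$,
\begin{equation}
(u - P(s))^r \circ \Psi(h) = \Psi\big(h \circ (P(u)-P(s))^r\big) = 0.
\end{equation}
As $\Psi(h) \neq 0$, the endomorphism $u - P(s)$ of $\Psi(N_{s,r})$ is not invertible. Therefore $\Psi(N_{s,r}) \cong N_{P(s),r}$. Since $\Psi$ is injective on isomorphism classes, $P$ is not constant. Then $P: k \rightarrow k$ is onto, which proves the claim.

{\em Step 3: the fundamental group.} Write $\pi = \pi_1(L)$. Take an irreducible representation of $\pi$ over $k$, possibly of infinite dimension, and realize it as $H(E)$. Then $E$ is primary, and so is $\Phi(E)$. By Step 2 and full faithfulness, $E$ is pulled back from $S^n$, so the representation is trivial.

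The augmentation ideal $I \subset k[\pi]$ is a finitely generated left module, because $\pi$ is finitely generated. If $I \neq 0$, it has an irreducible quotient. That quotient is trivial, which means that $I/I^2 \cong H_1(L;k)$ is nonzero, contrary to Step 1. Hence $I = 0$, and $\pi$ is trivial.
\end{proof}

The second result concerns the graded category. The argument is that of Hara-Wemyss \cite{hara-wemyss}, who treat $ADE$ surfaces, threefold flops and silting-discrete algebras. For spherical objects in the two-dimensional case, see also \cite{iuu,bdl}.

\begin{proposition}\label{th:bricks}
Let $M_1,\dots,M_r$ be objects of $\cD_\BF$. Suppose that $\Hom^{<0}(M_i,M_j) = 0$ for all $i,j$, and that $\Hom^0(M_i,M_j)$ is $\BF$ for $i = j$ and zero otherwise. Then the $M_i$ are distinct simple objects of one reachable heart. In particular, they are standard.
\end{proposition}

\begin{proof}
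Put $M = \bigoplus M_i$. Choose a reachable heart for which the interval $[b,a]$ containing the cohomology of $M$ is as short as possible. If $b<a$, then $\Hom(H^aM,H^bM) = 0$ by \eqref{eq:extreme}. The torsion pair generated by $H^aM$ therefore has $H^aM \in \cT$ and $H^bM \in \cF$. By \eqref{eq:tilt}, the cohomology of $M$ with respect to the tilt lies in $[b+1,a]$. The tilt is reachable by Theorem \ref{th:hearts}(i), so this contradicts minimality. After shifting the heart, we may therefore assume that it contains $M$.

Now tilt at the torsion pair $(\cT,\cF)$ generated by $M$. The new heart $\cH'$ is reachable and contains each $M_i$. Let $S \subset M_i$ be a simple subobject in $\cH'$. It lies in $\cT$, so there is a nonzero map $M_j \rightarrow S$ for some $j$. The composite $M_j \rightarrow S \hookrightarrow M_i$ is nonzero, hence an isomorphism by assumption. Thus $S = M_i$. The last statement is Lemma \ref{th:simples}.
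\end{proof}

\subsection{Geometric applications}
We begin by applying Theorem \ref{th:twist}.

\begin{proposition}\label{th:mod2}
Every closed exact Lagrangian submanifold $L \subset Q$ is a simply-connected mod $2$ homology sphere.
\end{proposition}

\begin{proof}
Nonzero vectors in the root lattice have square at least $2$. Hence no root is divisible by $2$. Also, roots $\alpha \neq \pm\alpha'$ are never congruent mod $2$, since $(\alpha-\alpha')/2$ has square at most $3/2$.

Let $c \in H_n(Q;\F_2)$ be the class of $L$, which might be zero. The condition $\zeta|_L = 0$ says that $\zeta(c) = 0$. If $\alpha$ is a root not congruent to $c$, then its reduction is not a $k$-multiple of $c$, so $\zeta(\alpha) = 0$ defines a proper subspace of $\{\zeta : \zeta(c) = 0\}$. Since $k$ is infinite, we can choose $\zeta$ with $\zeta(c) = 0$ outside all those subspaces. It vanishes on at most one pair of roots.

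By Theorem \ref{th:twist}(i), the nonzero category $\Loc(L)$ embeds into $\cS_\zeta$. This rules out case (ii) of that theorem, so $\cS_\zeta \simeq \Loc(S^n)$. Now apply Proposition \ref{th:recognition}.
\end{proof}

To work over $\Z$, we need to compare different characteristics.

\begin{lemma}\label{th:characteristic}
If two graded standard spheres are isomorphic over $\bar\QQ$, they are isomorphic over $\bar\F_p$ for every prime $p$.
\end{lemma}

\begin{proof}
After applying Dehn twists and a shift, we may assume that the spheres are $V_i$ and $\Sigma = \beta(V_j)[s]$. Here $\beta$ is a word in the Dehn twists, which we also read as an element of $\Br$. Over any $\BF$, the twist $T_\Sigma$ acts on objects as $\beta g_j\beta^{-1}$. Theorem \ref{th:hearts}(iii) for $\bar\QQ$ therefore shows that $\beta g_j \beta^{-1} = g_i$ in $\Br$. Over $\bar\F_p$, it follows that
\begin{equation}
T_{S_i}(\Sigma) \cong T_\Sigma(\Sigma) \cong \Sigma[1-n].
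\end{equation}
The functor $T_{S_i}$ does not change the cohomology of a dg module at vertices other than $i$. At those vertices, the cohomology of $\Sigma$ is finite-dimensional and isomorphic to a nontrivial shift of itself, hence zero. So each cohomology module of $\Sigma$ is a sum of copies of $S_i$. Since $\Sigma$ is spherical, \eqref{eq:extreme} forces $\Sigma \cong S_i[t]$ for some $t$. Finally, $\HF^*(V_i,\Sigma)$ is nonzero in degrees $0$ and $n$ over $\bar\QQ$, hence also over $\bar\F_p$. This gives $t = 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
By Proposition \ref{th:mod2}, $L$ is simply-connected and $H^2(L;\F_2) = 0$. So it has vanishing Maslov class and is {\em Spin}. Fix a grading. Because $\HF^*(L,L) \cong H^*(L)$, Lemma \ref{th:fukaya} and Proposition \ref{th:bricks} (with $r = 1$) apply. For each prime $p$, they give a graded standard sphere $\Sigma_p$ which is isomorphic to $L$ over $\bar\F_p$.

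The groups $\HF^*(L,\Sigma_p;\F_p)$ and $\HF^*(\Sigma_p,L;\F_p)$ are one-dimensional in degrees $0$ and $n$, and vanish otherwise. These degrees are not adjacent. Hence the corresponding groups over the local ring $\Z_{(p)}$ are free of the same ranks, and reduce to the given ones mod $p$. Choose generators in degree $0$. Their two products lie in $\HF^0(L,L) = \Z_{(p)}$ and $\HF^0(\Sigma_p,\Sigma_p) = \Z_{(p)}$, and are nonzero mod $p$, hence units. So $L \cong \Sigma_p$ over $\Z_{(p)}$, and therefore over $\bar\QQ$.

In particular, all the $\Sigma_p$ are isomorphic to $\Sigma = \Sigma_2$ over $\bar\QQ$. By Lemma \ref{th:characteristic}, $L \cong \Sigma$ over $\bar\F_p$ for every $p$. The previous argument can now be repeated over $\Z$: the Floer groups are free, and the products of the degree $0$ generators are integers divisible by no prime. Thus $L \cong \Sigma$ over $\Z$.

It follows that $H^*(L;\Z) \cong H^*(S^n;\Z)$. Being simply-connected, $L$ is a homotopy sphere. By \eqref{eq:k0}, $[L] = [\Sigma]$. This class is the image of some $\pm[V_i]$ under a diffeomorphism of $Q$, so it is primitive.
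\end{proof}

\begin{proof}[Proof of Theorem \ref{th:disjoint}]
By Proposition \ref{th:mod2}, the $L_i$ define objects of $\cD_\C$, and by disjointness there are no morphisms of any degree between them. Proposition \ref{th:bricks} makes them distinct simple objects of a reachable heart. The simple objects of that heart form a basis of $K_0(\cD)$, so \eqref{eq:k0} gives the first statement.

By Theorem \ref{th:hearts}(ii), an element of $\Br$ takes the $L_i$ to objects $\iota E_i$, where the classes $\gamma_i = [E_i]$ are roots and form part of a basis of the root lattice. By \eqref{eq:immersion}, they are pairwise orthogonal. A root in their real span is an integer combination of them with square $2$, hence is one of the $\pm\gamma_i$. Now, if one intersects a root system with a linear subspace, any system of simple roots for the intersection extends to one for the whole root system \cite[Chapter VI, \S 1.7]{bourbaki}. So $\gamma_1,\dots,\gamma_r$ are orthogonal members of a system of simple roots. They correspond to $r$ pairwise non-adjacent vertices of $\Delta$.
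\end{proof}

\section{Twisted microsheaves\label{sec:twisted}}

\subsection{Setup}
It remains to prove Theorem \ref{th:twist}. We first state what is needed from \cite[Theorems 1.1 and 1.3, and Section 10]{nadler-shende}; see also \cite[Section 4]{ckns} for Maslov data. That theory allows coefficients in any compactly generated stable symmetric monoidal $\infty$-category. We use dg modules over $R = \F_2$ or $R = K$.

Let $\Pic(R)$ be the space of invertible dg $R$-modules. There is a canonical map $B(U/O) \rightarrow B^2\Pic(R)$, compatible with extension of scalars. {\em Maslov data} $\sigma$ on a Liouville domain $W$ consist of a nullhomotopy of
\begin{equation}
W \xrightarrow{TW} BU \longrightarrow B(U/O) \longrightarrow B^2\Pic(R).
\end{equation}
A stable Lagrangian polarization provides Maslov data, and all choices form a torsor over the space of maps $W \rightarrow B\Pic(R)$. Along a smooth Lagrangian submanifold $Y$, one can compare $\sigma$ with the fibre polarization of $T^*Y$. The difference is a map
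\begin{equation}
o(\sigma,Y): Y \longrightarrow B\Pic(R).
\end{equation}

\begin{theorem}[Nadler-Shende]\label{th:ns}
Let $W$ be a Liouville domain with Maslov data $\sigma$, whose skeleton $\Lambda$ has a Whitney stratification by isotropic submanifolds.

(i) Microsheaves on the contactization $W \times \R$, supported on $\Lambda \times \{0\}$, form a sheaf $\msh_\sigma$ of $R$-linear stable $\infty$-categories on $\Lambda$. It depends locally on the contact manifold, the support and $\sigma$. For a conic support in a cotangent bundle with its fibre polarization, the construction gives the usual microlocalization of sheaves \cite{kashiwara-schapira}.

(ii) On an open subset $Y \subset \Lambda$ which is a smooth Lagrangian submanifold, $\msh_\sigma$ is the sheaf of local systems twisted by $o(\sigma,Y)$.

(iii) Let $L \subset W$ be a closed exact Lagrangian submanifold. A nullhomotopy of $o(\sigma,L)$ determines a fully faithful functor from local systems of dg $R$-modules on $L$ to $\msh_\sigma(\Lambda)$.
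\end{theorem}

The functor in (iii) is built from sheaf operations, so it is exact and linear over $R$. We need no other information about it.

Give $Q$ the Liouville form of the plumbing whose skeleton is $\Lambda = V_1 \cup \cdots \cup V_m$. Near each double point, the form is $\frac12\sum (p_j\,dq_j - q_j\,dp_j)$, and $\Lambda = \{p = 0\} \cup \{q = 0\}$. Exactness of a Lagrangian does not depend on the primitive, since $H^1(Q;\R) = 0$. We take $W \subset Q$ to be a domain large enough to contain the Lagrangian under consideration. As $Q$ is a smooth affine hypersurface, $TQ$ is stably trivial. This gives a stable polarization, and hence Maslov data $\sigma_0$ defined over $\F_2$.

For $n \geq 3$ we have
\begin{equation}\label{eq:pic}
\pi_n(B\Pic(K)) = \pi_{n-1}(\Pic(K)) = \pi_{n-2}(\mathit{GL}_1(K)) = K^{2-n} \cong k.
\end{equation}
Concretely, $c \in k$ corresponds to the rank one local system on $S^{n-1}$ with holonomy $c$, used as a clutching function. Given $\zeta \in H^n(Q;k)$, put $\zeta_i = \zeta(\alpha_i)$. Choose a small closed ball $B_i \subset V_i$ away from the double points, and consider
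\begin{equation}\label{eq:zeta}
\tilde\zeta: Q \longrightarrow \Lambda \longrightarrow \bigvee_i B_i/\partial B_i \longrightarrow B\Pic(K).
\end{equation}
The first map is a retraction, the second one collapses the complement of the balls, and the third one represents $\zeta_i$ on the $i$-th sphere. Define
\begin{equation}
\sigma_\zeta = \sigma_0 + \tilde\zeta, \qquad \cS_\zeta = \msh_{\sigma_\zeta}(\Lambda).
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:twist}(i)]
We have $o(\sigma_\zeta,L) = o(\sigma_0,L) + \tilde\zeta|_L$. The first summand factors through $B\Pic(\F_2) = B\Z \simeq S^1$. The map from that circle to $B\Pic(K)$ is the loop given by the module $K[1]$. It is nullhomotopic, because $K[1] \cong K$.

The map $\tilde\zeta$ lifts to the $(n-1)$-connected cover of $B\Pic(K)$. Since $L$ has dimension $n$, obstruction theory and \eqref{eq:pic} show that maps from $L$ to that cover are classified by $H^n(L;k)$. The class of our map is $\zeta|_L = 0$. So both summands are nullhomotopic, and Theorem \ref{th:ns}(iii) applies.
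\end{proof}

\subsection{Gluing along the skeleton}
Related computations, for nodal curves and for untwisted plumbings, can be found in \cite{bezrukavnikov-kapranov,karabas-lee}. We give the argument in the form needed here.

\begin{lemma}\label{th:node}
Near a double point of $\Lambda$, microsheaves with coefficients in $K$ are equivalent to diagrams of dg $K$-modules
\begin{equation}
x: X \longrightarrow X', \qquad y: X' \longrightarrow X,
\end{equation}
subject to no relations. Their restrictions to the two punctured branches, each homotopy equivalent to $S^{n-1}$, are the local systems with stalks $X$ and $X'$, and with holonomies $yx$ and $xy$ respectively.
\end{lemma}

\begin{proof}
We work over $\F_2$, keeping track of degrees, and extend scalars at the end. Shifting the $\R$-coordinate of the contactization by $\pm\frac12\sum p_jq_j$ changes the Liouville form to $\sum p_j\,dq_j$, and fixes $\Lambda \times \{0\}$. So we are dealing with sheaves on $\R^n$ whose microsupport lies in the union of the zero-section and $T_0^*\R^n$. These are the sheaves which are locally constant away from $0$.

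Such a sheaf is given by a local system on $S^{n-1}$, say with stalk $X$ and holonomy $z: X \rightarrow X[2-n]$, a stalk $X_0$ at the origin, and a map from $X_0$ to the global sections of the local system. Those global sections are the homotopy fibre of $z$. A map to that fibre consists of a map $X_0 \rightarrow X$, together with a factorization $z \simeq yx$ through $x: X \rightarrow X' = \mathit{Cone}(X_0 \rightarrow X)$. Conversely, $x$ and $y$ determine all these data. This identifies the category with dg modules over the path algebra on $x$ and $y$, where $|x| = 0$ and $|y| = 2-n$. It also describes the first restriction.

The second restriction is given by the Fourier-Sato transform away from the origin. Its stalk is the microstalk of our sheaf, which is $X'$ up to a shift. Its holonomy is a natural endomorphism, of degree $2-n$, of the functor $X'$. By the Yoneda Lemma, such natural endomorphisms are elements of $\F_2[xy]$. As $n \geq 3$, the holonomy must be either $xy$ or $0$. The Fourier-Sato transform is an equivalence onto the corresponding category for the dual vector space \cite[Section 3.7]{kashiwara-schapira}, so local systems with nonzero holonomy do occur. This excludes $0$.
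\end{proof}

Write $i \sim j$ for adjacent vertices of $\Delta$.

\begin{proposition}\label{th:gluing}
$\cS_\zeta$ is equivalent to the $\infty$-category of the following data: a dg $K$-module $X_i$ for each vertex; maps $x_{ji}: X_i \rightarrow X_j$ for all $i \sim j$; and for each $i$, a homotopy
\begin{equation}\label{eq:relation}
\sum_{j \sim i} x_{ij}x_{ji} \simeq \zeta_i \cdot \mathit{id}_{X_i}.
\end{equation}
\end{proposition}

\begin{proof}
Let $V_i^\circ$ be $V_i$ with its double points removed. It is simply-connected, so $o(\sigma_0,V_i^\circ)$ can be trivialized over $\F_2$. By Theorem \ref{th:ns}(ii), microsheaves on $V_i^\circ$ are then local systems twisted by $\tilde\zeta$. The twist is supported in $B_i$.

The complement of the interior of $B_i$ in $V_i^\circ$ is homotopy equivalent to a wedge of $(n-1)$-spheres, one for each $j \sim i$. A local system on it is a dg module $X_i$ with endomorphisms $z_{ij}$, the holonomies around the punctures. Up to signs, the homotopy class of $\partial B_i$ is the sum of the classes of those spheres. The Hurewicz map of the loop space is additive, so the holonomy along $\partial B_i$ is $\sum_j z_{ij}$. By the description of \eqref{eq:pic}, a twisted local system on $B_i$ is a dg module, and its restriction to the boundary has holonomy $\zeta_i \cdot \mathit{id}$. Extending over $B_i$ therefore amounts to choosing a homotopy $\sum_j z_{ij} \simeq \zeta_i \cdot \mathit{id}$.

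Now cover $\Lambda$ by the $V_i^\circ$ and small neighbourhoods of the double points. On each overlap we have two identifications of microsheaves with local systems, the one just used and the one from Lemma \ref{th:node}. Both are defined over $\F_2$. They differ by a map $S^{n-1} \rightarrow \Pic(\F_2) = \Z$, that is, by a shift, which we absorb using $\tau$. The sheaf property expresses $\cS_\zeta$ as the fibre product in which $(X_i,z_{ij})$ is identified with $(X_i,x_{ij}x_{ji})$. This is the stated description.
\end{proof}

\subsection{Reflection functors}
Let $\Pi^\zeta$ be the deformed preprojective algebra over $k$. Its modules are collections of vector spaces $X_i$ and maps $x_{ji}$, for which \eqref{eq:relation} holds as an equality. Thus the cohomology of an object of $\cS_\zeta$ is a $\Pi^\zeta$-module. The associated graded of $\Pi^\zeta$, for the filtration by path length, is a quotient of the ordinary preprojective algebra $\Pi^0$. Since $\Delta$ is Dynkin, $\Pi^0$ is finite-dimensional, and hence so is $\Pi^\zeta$.

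Let $s_i$ be the simple reflections, acting on $\zeta$ by $(s_i\zeta)(\alpha) = \zeta(s_i\alpha)$. In characteristic $2$, $s_i$ replaces $\zeta_j$ by $\zeta_j+\zeta_i$ for $j \sim i$, and leaves the other coordinates unchanged. For modules, the next two lemmas are due to Crawley-Boevey-Holland \cite{cbh}. We include proofs to cover characteristic $2$ and the homotopy version.

\begin{lemma}\label{th:reflection}
There is an equivalence $\cS_\zeta \simeq \cS_{s_i\zeta}$. If $\zeta_i \neq 0$, there is also an equivalence between modules over $\Pi^\zeta$ and over $\Pi^{s_i\zeta}$, which acts by $s_i$ on dimension vectors.
\end{lemma}

\begin{proof}
If $\zeta_i = 0$ then $s_i\zeta = \zeta$, so assume that $\zeta_i \neq 0$. Put $Y = \bigoplus_{j \sim i} X_j$. The data at the vertex $i$ consist of maps
\begin{equation}\label{eq:ab}
X_i \stackrel{a}{\longrightarrow} Y \stackrel{b}{\longrightarrow} X_i
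\end{equation}
and a homotopy $ba \simeq \zeta_i$. They exhibit $X_i$ as a retract of $Y$. In a stable $\infty$-category, this is equivalent to giving a splitting $Y \simeq X_i \oplus X_i'$, where $a$ is the inclusion and $b$ is $\zeta_i$ times the projection. Let $a',b'$ be the corresponding maps for $X_i'$. Then $b'a' \simeq \zeta_i$ and $ab + a'b' \simeq \zeta_i \cdot \mathit{id}_Y$, naturally in the splitting.

For $j \sim i$, the term $x_{ji}x_{ij}$ in the relation at $j$ is the $j$-th diagonal entry of $ab$. Replacing it by the corresponding entry of $a'b'$ turns that relation into the one with $\zeta_j + \zeta_i$ on the right. So exchanging the two summands defines a functor $\cS_\zeta \rightarrow \cS_{s_i\zeta}$, and exchanging them again gives its inverse. The same construction applies to modules, where $\dim X_i' = \dim Y - \dim X_i$.
\end{proof}

\begin{lemma}\label{th:roots}
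The dimension vector $d$ of a simple $\Pi^\zeta$-module is a root, and $\zeta(d) = 0$.
\end{lemma}

\begin{proof}
We use induction on the total dimension, for all $\zeta$ at once. Since $(d,d) > 0$, there is an $i$ with $(d,\alpha_i) > 0$. In the notation of \eqref{eq:ab}, this says that $\dim Y < 2\dim X_i$. If $\zeta_i \neq 0$, Lemma \ref{th:reflection} yields a smaller simple module over $\Pi^{s_i\zeta}$ with dimension vector $s_id$, and the induction hypothesis applies. If $\zeta_i = 0$, then $ba = 0$, so $a$ is not injective or $b$ is not surjective. Our module then has a nonzero submodule or quotient supported at $i$. By simplicity, $d = \alpha_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:twist}(ii) and (iii)]
If $\zeta$ vanishes on no root, Lemma \ref{th:roots} shows that $\Pi^\zeta$ has no simple modules, hence is zero. Then every object of $\cS_\zeta$ is acyclic, which proves (ii).

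Suppose that $\zeta$ vanishes on exactly one pair of roots. The Weyl group acts transitively on roots, so by Lemma \ref{th:reflection} we may assume that the pair is $\pm\alpha_1$. By Lemma \ref{th:roots}, the idempotent of any vertex $j \neq 1$ annihilates all simple $\Pi^\zeta$-modules. It therefore lies in the Jacobson radical, and is zero. Consequently, every object of $\cS_\zeta$ has $X_j \simeq 0$ for $j \neq 1$. Of the data in Proposition \ref{th:gluing}, there remain only $X_1$ and a homotopy from the zero endomorphism of $X_1$ to itself. Such a homotopy is a closed endomorphism of $X_1$. Thus $\cS_\zeta$ is the derived category of dg $K[u]$-modules, which is $\Loc(S^n)$.
\end{proof}

\end{document}
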